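\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\Ad{\mathbb A}
\newcommand\F{\mathbb F}
\newcommand\E{\mathbb E}
\newcommand\Prob{\mathbb P}
\newcommand\uf{\mathfrak u}
\newcommand\ef{\mathfrak e}
\newcommand\Nb{\mathbf N}
\newcommand\Ac{\mathcal A}
\newcommand\ep{\varepsilon}
\newcommand\wh{\widehat}
\numberwithin{equation}{section}
\newtheoremstyle{numbered}{9pt}{9pt}{\itshape}{0pt}{\bfseries}{}{ }
 {\thmnumber{(#2)}\thmname{ #1}\thmnote{ #3}}
\theoremstyle{numbered}
\newtheorem{thm}[equation]{Theorem.}
\newtheorem{pro}[equation]{Proposition.}
\newtheorem{lem}[equation]{Lemma.}
\newtheorem{cor}[equation]{Corollary.}
\newtheorem{dfn}[equation]{Definition.}

\begin{document}
\title[Almost invariance on groups of finite rank]
{Almost invariance of random walks\\ on solvable groups of finite rank}
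\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer a question of Erschler about random walks on polycyclic groups and,
more generally, on solvable groups of finite Pr\"ufer rank: is the law at
time $n$ almost invariant under translations of length $o(\sqrt n)$? In the
pointwise sense in which the question was posed, the answer is negative,
already for the lattices of Sol. In total variation, it is positive for every
finitely generated group of this class and every symmetric, aperiodic step
distribution with finite generating support. More precisely, translation by
$g$ changes the law by at most $C(|g|/\sqrt n)^\beta$. We deduce a scale
invariant H\"older estimate for harmonic functions, and a bound of order
diameter squared for the mixing times of all finite quotients.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

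\subsection*{A. The lattices of Sol}
Take $A\in \mathrm{SL}_2(\Z)$ with trace at least $3$, and let
$G_A=\Z^2\rtimes\langle t\rangle$, where $tzt^{-1}=Az$. This polycyclic group
is a lattice in Sol. It has exponential growth, yet a symmetric random walk
on it travels only a distance of order $\sqrt n$ in $n$ steps. On $\Z^d$, a
displacement much smaller than $\sqrt n$ has almost no effect on the law of
the walk. Is the same true on $G_A$?

There are two ways to make this precise. Let $G$ be a finitely generated
group. We call a probability measure $\mu$ on $G$ \emph{admissible} if it is
symmetric and aperiodic, and its support is a finite generating set. We write
$|\cdot|$ for the corresponding word length, $\mu^n$ for the $n$-th
convolution power, and $(X_n)$ for the right random walk started at the
identity $e$. Following {\sc Erschler}~\cite{Er}, the distributions of the
walk are \emph{almost invariant} on the scale $r(n)$ if
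\begin{equation}\label{AI}
\max_{|g|\le r(n)}\Bigl|\frac{\mu^n(X_ng)}{\mu^n(X_n)}-1\Bigr|\to0
\quad\text{in probability.}
\end{equation}
They are \emph{individually} almost invariant if the exceptional event is
allowed to depend on $g$. This amounts to
\begin{equation}\label{IAI}
\max_{|g|\le r(n)}\|\delta_g*\mu^n-\mu^n\|_1\to0 .
\end{equation}
By symmetry of $\mu$, it does not matter on which side $g$ acts.

Erschler proved \eqref{AI} on all scales $r(n)=o(\sqrt n)$ for the standard
switch--walk--switch walks on lamplighter groups over $\Z$. She asked
\cite[Section 1]{Er} whether it holds for symmetric, finitely supported walks
on groups of finite Pr\"ufer rank, and in particular on polycyclic groups.
Our first result says that it does not.

\begin{thm}\label{th-no}
Let $\mu$ be an admissible measure on $G_A$ with support in
$\Z^2\cup\{t,t^{-1}\}$, such that $\mu(e)>0$ and
$\mu(t)\operatorname{tr}A>1$. With probability tending to $1$, there is $g$
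with $|g|\le n^{2/5}$ and
$$
\Bigl|\log\frac{\mu^n(X_ng)}{\mu^n(X_n)}\Bigr|\ge n^{1/3}.
$$
\end{thm}

Every $G_A$ carries such measures. If $\operatorname{tr}A\ge8$, one may take
the uniform measure on $e$, the three standard generators and their inverses.

\subsection*{B. General groups of finite rank}
A group has \emph{finite Pr\"ufer rank} if its finitely generated subgroups
can be generated by a bounded number of elements. Among the solvable examples
are all polycyclic groups, the Baumslag--Solitar groups $\mathsf{BS}(1,q)$,
and Abels' groups. Our main result shows that the failure in Theorem
\ref{th-no} is caused entirely by letting $g$ depend on $X_n$.

\begin{thm}\label{th-main}
Let $G$ be a finitely generated, virtually solvable group of finite Pr\"ufer
rank, and let $\mu$ be admissible. There are $C,\beta>0$ such that
$$
\|\delta_g*\mu^n-\mu^n\|_1\le C\Bigl(\frac{|g|}{\sqrt n}\Bigr)^{\beta}
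\quad\text{for all } g\in G,\ n\ge1 .
$$
In particular, \eqref{IAI} holds on every scale $r(n)=o(\sqrt n)$.
\end{thm}

\begin{cor}\label{cor-main}
In this situation the following hold, with $C,\beta>0$ depending only on
$(G,\mu)$.
\begin{itemize}
\item[(a)] If $u$ is $\mu$-harmonic in the ball $B(x,R)$ and $y\in B(x,R)$,
then
$$|u(x)-u(y)|\le C\bigl(|x^{-1}y|/R\bigr)^\beta\max_{B(x,R+1)}|u| .$$
\item[(b)] On every finite Schreier graph of $G$, the induced walk has total
variation mixing time at most $C$ times the square of the diameter.
\end{itemize}
\end{cor}

For the walks of Theorem \ref{th-main} one knows that
\begin{equation}\label{diff}
\E\max_{j\le n}|X_j|\le C\sqrt n ;
\end{equation}
see {\sc Peres and Zheng}~\cite{PZ} and {\sc Brieussel, Tessera and
Zheng}~\cite{BTZ}. Hence the scale $\sqrt n$ is optimal whenever $G$ is
infinite. We do not determine the best exponent $\beta$.

Let us relate these results to earlier work. First, on virtually nilpotent
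groups Theorem \ref{th-main} holds with $\beta=1$, by the gradient estimate
of {\sc Hebisch and Saloff-Coste}~\cite[Theorem 5.1]{HS}. The mixing bound
for nilpotent groups is due to {\sc Diaconis and Saloff-Coste}~\cite{DS}.
Both arguments depend on polynomial volume bounds.

Second, the entropy inequality of {\sc Erschler and Karlsson}~\cite{EK}
applies to all groups. Together with \eqref{diff}, it gives \eqref{IAI} for
$r(n)=o(n^{1/4})$. To our knowledge this was the best general result for
polycyclic groups. For generators $g$, the norm in \eqref{IAI} has recently
been studied by {\sc Hutchcroft and Lopez}~\cite{HL} and
{\sc Gournay}~\cite{Gou}, who obtain general lower bounds and discuss wreath
products.

Third, several of our tools have precedents. Coupling a nilpotent diffusion
one layer at a time goes back to {\sc Ben Arous, Cranston and
Kendall}~\cite{BCK}. The Fourier analysis of affine random sums is that of
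{\sc Chung, Diaconis and Graham}~\cite{CDG}; see also
{\sc Hildebrand}~\cite{Hi}. Assigning different summands to different scales
is familiar from Bernoulli convolutions, as in {\sc Varj\'u}~\cite{Va}.
Lemma \ref{lem-comm} is a form of the quasirandomness principle of
{\sc Gowers}~\cite{Gow}.

The plan is the following. Theorem \ref{th-no} is proved in Section
\ref{sol} by surgery on paths. In Section \ref{graded} we reduce Theorem
\ref{th-main} to an induction, each step of which adds an abelian normal
subgroup $Z$. This subgroup is a lattice in a space with \emph{neutral}
directions, on which $G$ acts isometrically, and \emph{hyperbolic} ones. The
neutral directions are treated in Section \ref{neutral} by means of induced
representations. The hyperbolic ones are treated in Section \ref{hyp}, where
smoothness is propagated along the path from a single step up to the
diffusive scale. Section \ref{end} completes the induction. The Appendix
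supplies the property of Brownian motion that keeps this propagation going.

We write $\lesssim$ and $\asymp$ for comparisons up to constants. Large
constants $C,K$ and small constants $a>0$ may change from one statement to
the next.

\section{More on the lattices of Sol}\label{sol}

Let $\lambda>1$ be the large eigenvalue of $A$, and choose real coordinates
$z_\pm$ with $(Az)_\pm=\lambda^{\pm1}z_\pm$. The \emph{level} of $zt^k$ is
$k$. A step $\xi\in\Z^2$ made at level $k$ adds $A^k\xi$ to $z$. The idea is
that a path which crosses $r$ levels only once, and leaves no trace there,
ends in a set of density about $\lambda^{-r}$, although such paths have much
larger probability.

\begin{proof}[Proof of Theorem \ref{th-no}]
We have $\sum_{|l|\le L}\mu^L(t^l)\lambda^l\ge(\mu(t)\operatorname{tr}A)^L$.
For large $L$ some term exceeds $1$, necessarily with $l>0$. Fix such $L,l$
and write $\mu^L(t^l)\lambda^l=e^{2al}$. Put $r=l\lceil n^{3/8}\rceil$.

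\smallskip\noindent\emph{Step 1: boxes.}
For $i\le j$ let
$$
P(i,j)=\{z\in\Z^2:|z_+|\le n^2\lambda^j,\ |z_-|\le n^2\lambda^{-i}\},
$$
and let $mP(i,j)$ be defined with both bounds multiplied by $m$. Applying
$A^{-i}$ shows that $|mP(i,j)|\asymp n^4\lambda^{j-i}$ for fixed $m$. For
large $n$, the total contribution of at most $n$ steps made at levels in
$[i,j]$ lies in $P(i,j)$. Put $P=P(-r,2r)$. Since $|z|\lesssim\log(2+\|z\|)$
on $\Z^2$, the elements of $3P$ have length $O(r)$. Let
$$
\mathcal V=\Bigl\{x:\ \max_{3P\cdot x}\mu^n\le e^{ar}\min_{3P\cdot x}\mu^n\Bigr\}.
$$
As $\mu^n$ is symmetric, it suffices to show that $\mu^n(\mathcal V)\to0$.

\smallskip\noindent\emph{Step 2: a thin set.}
Let $\mathcal Y$ consist of all $(z+z')t^k$ with $z,z'\in\Z^2$,
$|z_+|\le n^2$ and $|z'_-|\le n^2\lambda^{-r}$. If two such points lie in
$P\cdot x$, then their $z$ differ by an element of $4P(-r,0)$, and their $z'$
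by an element of $4P(r,2r)$. Thus
$|\mathcal Y\cap P\cdot x|\lesssim n^8\lambda^{2r}$ for every $x$. Put
$\mathcal Y'=\mathcal Y\cap2P\cdot\mathcal V$. Every $y\in\mathcal Y'$
satisfies $\mu^n(y)\le e^{ar}\mu^n(P\cdot y)/|P|$. Summation over $y$ gives
\begin{equation}\label{thin}
\mu^n(\mathcal Y')\lesssim n^4e^{ar}\lambda^{-r}.
\end{equation}

\noindent\emph{Step 3: surgery.}
Consider a path of length $n$ that ends at a level $\ge2r$. Its \emph{data}
are the list of its excursions below level $0$ that reach $-r$, the list of
its completed excursions above level $r$ that reach $2r$, and its final piece
after the last visit to level $r$. Each piece is recorded as a sequence of
increments. All remaining steps are made at levels in $[-r,2r]$.

Call the path \emph{good} if there are at most $n^{1/3}$ pieces, of total
length at most $n-Lr/l$. The level is a lazy simple random walk, so the
expected number of pieces is $O(n/r^2)=O(n^{1/4})$. With probability tending
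to $1$, every crossing of $[0,r]$ takes more than $Lr/l$ steps. Hence the
paths that end at a level $\ge2r$ and are not good have probability $o(1)$.

From the data of a good path we build new paths of length $n$. They begin with
a piece of the required length from level $0$ to level $0$ that stays in
$[-r,0]$. Then come the low excursions, then any $Lr/l$ steps with product
$t^r$, then the high excursions and the final piece. The new endpoint lies in
$\mathcal Y$, and differs from the old one by a left factor in $2P$.

Let $w$ be the product of the probabilities of all increments in the data.
The original paths with these data have total probability at most
$e^{o(r)}w$, by a union bound over the starting times of the pieces. The
initial piece of the new path has probability
$\gtrsim r^{-3}e^{-Cn/r^2}=e^{-o(r)}$, by the first term of the eigenfunction
expansion on an interval (add a holding step for odd lengths). So the new
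paths have total probability at least $e^{-o(r)}e^{2ar}\lambda^{-r}w$.
Finally, a new path arises from at most $e^{o(r)}$ data, since these are
determined by the cutting times. Therefore
$$
\mu^n(\mathcal Y')\ge e^{-o(r)}e^{2ar}\lambda^{-r}\,
\Prob[X_n\in\mathcal V,\text{ the path is good}].
$$
By \eqref{thin}, the last probability tends to $0$. Exchanging $t$ and
$t^{-1}$ deals with final levels $\le-2r$, and the levels in between have
probability $o(1)$.
\end{proof}

\section{Graded groups}\label{graded}

\subsection*{A. The overlap property}
We say that $(G,\mu)$ has the \emph{overlap property} if there are $K,a>0$
such that
\begin{equation}\label{O}
\|\delta_g*\mu^n-\mu^n\|_1\le2-2a\quad\text{whenever }n\ge K|g|^2 .
\end{equation}
The left side is non-increasing in $n$. We may therefore replace $\mu$ by a
convolution power when proving \eqref{O}.

\begin{lem}\label{lem-iter}
Together, \eqref{diff} and \eqref{O} imply the conclusions of Theorem
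\ref{th-main} and Corollary \ref{cor-main}.
\end{lem}

\begin{proof}
Start two walks at distance $D_0$. If their distance after $k$ rounds is
$D_k>0$, let them run for $\lceil KD_k^2\rceil$ steps, with an optimal
coupling of the endpoints. Once $D_k=0$, they move together. Each of the two
is a $\mu$-walk. Let $\Delta_k$ be the sum of their maximal displacements in
the round that starts at distance $D_k$. Conditionally on the past,
$\E\Delta_k\le CD_k$ and $D_{k+1}\le D_k+\Delta_k$, while $D_{k+1}=0$ with
probability at least $a$. H\"older's inequality gives
$$
\E D_{k+1}^\beta\le(1-a)^{1-\beta}(1+C)^\beta\,\E D_k^\beta .
$$
For small $\beta$ the factor is less than $1$, so
$\sum_k\E D_k^\beta\lesssim D_0^\beta$. Hence the coupling time $\tau$
satisfies $\E\tau^{\beta/2}\lesssim D_0^\beta$, and
$\E(\sum_k\Delta_k)^\beta\lesssim D_0^\beta$.

The first bound gives Theorem \ref{th-main}. By the second, the walks from
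$x$ and $y$ leave $B(x,R)$ at the same point except with probability
$O((D_0/R)^\beta)$, which gives (a). Any two vertices of a Schreier graph
have lifts to $G$ whose distance is at most the diameter. Thus Theorem
\ref{th-main} gives (b).
\end{proof}

\subsection*{B. Passing to a graded cover}

\begin{dfn}
A finitely generated group $G$ is \emph{graded of step $d$} if it is a
Zariski dense subgroup of $H(\Q)$, where $H=U\rtimes T$ is a linear algebraic
$\Q$-group of the following kind. The identity component of $T$ is a torus,
$U$ is unipotent, and its Lie algebra is a direct sum
$\uf=\uf_1\oplus\dots\oplus\uf_d$ of $T$-invariant rational subspaces with
$[\uf_1,\uf_j]=\uf_{j+1}$, where $\uf_{d+1}=0$.
\end{dfn}

Graded groups are virtually solvable of finite Pr\"ufer rank, so \eqref{diff}
applies to them.

\begin{lem}\label{lem-cover}
It suffices to prove \eqref{O} for graded groups and $\mu(e)>0$.
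\end{lem}

\begin{proof}
Replace $\mu$ by $\mu^2$. If a group maps onto $G$, we can lift $\mu$ to a
symmetric, finitely supported measure that charges the identity, and pass to
the subgroup generated by its support. Each $g\in G$ has a lift of the same
length, so \eqref{O} descends to $G$.

A finitely generated solvable group of finite Pr\"ufer rank is minimax
\cite{LR}. By {\sc Kropholler and Lorensen}~\cite{KL}, a finitely generated,
virtually solvable minimax group is a quotient of one that is virtually
torsion-free, and the latter is linear over $\Q$ \cite[Section 5.1]{LR}. So
let $G\le\mathrm{GL}_m(\Q)$. Its Zariski closure has a Levi decomposition
$U\rtimes T$ over $\Q$ \cite{Mo}, and the identity component of $T$ is a
torus.

Choose a $T$-invariant rational complement $\uf_1$ of $[\uf,\uf]$. Let
$\widetilde U$ be the free nilpotent group on $\uf_1$ with the same step as
$U$, and lift $\mu$ along $\widetilde U\rtimes T\to U\rtimes T$. The Zariski
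closure of the lifted group meets $\widetilde U$ in a subgroup that maps onto
$U$, hence onto the abelianization of $\widetilde U$. Thus the closure
contains $\widetilde U$, and the lifted group is graded.
\end{proof}

\subsection*{C. Word length}
From now on $G$ is graded of step $d\ge1$, and $\mu(e)>0$. We measure
distortion in a locally compact envelope of $G$. Compare {\sc Osin}~\cite{Os}
for the exponential radical, {\sc Breuillard}~\cite{Br} for the removal of
rotations, and {\sc Cornulier and Tessera}~\cite{CT} for $p$-adic envelopes.

Choose $q$ with $G\subset H(\Z[1/q])$, and put
$\Ad=\R\times\prod_{p|q}\Q_p$. A \emph{space} will be a product of finite
dimensional normed vector spaces over the factors $\F$ of $\Ad$, with the
maximum norm. The real factor is Euclidean. We identify unipotent groups with
their Lie algebras.

Let $\Gamma$ be the intersection of $G$ with the identity component $H^\circ$,
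and let $N=G\cap U$. Then $\Lambda=G/N\subset T(\Q)$ contains the finitely
generated abelian group $\Lambda_0=\Gamma/N$ with finite index. The Zariski
closure $\Nb$ of $N$ contains $[H^\circ,H^\circ]$, because
$N\supset[\Gamma,\Gamma]$.

Let $\wh N$ be the closure of $N\cdot\Nb(\R)$ in $\Nb(\Ad)$. Since $N$
contains a finite index subgroup of $\Nb(\Z)$, the group $\wh N$ is open in
$\Nb(\Ad)$, and $N$ is a cocompact lattice in it. Consequently $N$ has finite
index in $\wh N\cap\Nb(\Z[1/q])$, and
\begin{equation}\label{cocompact}
N\cap\mathbf M(\Q)\text{ is cocompact in }\wh N\cap\mathbf M(\Ad)
\text{ for each $\Q$-subgroup }\mathbf M\subset\Nb .
\end{equation}
Also, $G$ is a cocompact lattice in $G\wh N$. We use $|\cdot|$ for a word
length of this compactly generated group as well. On $G$ it is comparable to
the original one.

The action of $\Lambda_0\subset T(\Q)$ is semisimple. It splits $\uf(\Ad)$
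into graded subspaces $\uf^\alpha$, $\alpha\in\operatorname{Hom}(\Lambda_0,\R)$,
with $\|tx\|\asymp e^{\alpha(t)}\|x\|$ on $\uf^\alpha$. By the Jacobi identity,
\begin{equation}\label{edef}
\ef=\sum_{\alpha\ne0}\uf^\alpha+\sum_{\alpha\ne0}[\uf^\alpha,\uf^{-\alpha}]
\end{equation}
is a graded ideal. Let $E$ be the corresponding group, and let $x\mapsto\bar x$
be the projection of $U(\Ad)$ onto the real factor $\bar U$ of $U(\Ad)/E$.

\begin{lem}\label{lem-length}
We have $E\subset\wh N$, the group $\wh N/E\,\Nb(\R)$ is compact, and
$$
1+|x|\asymp\log(2+\|x\|)+|\bar x|_{\bar U}\qquad(x\in\wh N).
$$
\end{lem}

\begin{proof}
\emph{Step 1: the group $E$.}
For $\gamma\in\Gamma$, let $\mathfrak s_\gamma\subset\uf(\Ad)$ be the
subspace contracted by $\operatorname{Ad}\gamma$. These subspaces generate a
$\Gamma$-invariant subalgebra, which is $H^\circ$-invariant by Zariski
density. On any invariant quotient of $\uf$, the element $\gamma$ has the
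same eigenvalues as its image in $T$. Hence this subalgebra is $\ef$.

If $x\in\mathfrak s_\gamma$, then $\gamma^kx\gamma^{-k}$ lies in a fixed
compact identity neighbourhood of $\wh N$ for some $k\lesssim\log(2+\|x\|)$.
By induction on the nilpotency step, each $x\in E$ is a product of boundedly
many elements of finitely many fixed $\mathfrak s_\gamma$, with norms
polynomially bounded in $\|x\|$. So $E\subset\wh N$, and
$|x|\lesssim\log(2+\|x\|)$ on $E$.

\smallskip\noindent\emph{Step 2: the $p$-adic factors.}
The group $\Lambda$ acts boundedly on $\uf(\Ad)/\ef$. Modulo $E$, the
$U$-components of the elements of $G$ therefore lie in a subgroup generated
by a compact set. In a $p$-adic unipotent group such a subgroup is bounded.
This proves the compactness assertion.

\smallskip\noindent\emph{Step 3: removing rotations.}
The quotient of $\Gamma\wh N$ by the kernel of $\wh N\to\bar U$ is
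$$
Q=\{(u,t)\in\bar U\rtimes\Lambda_0:\ u\equiv\iota(t)\bmod\Nb(\R)\},
$$
where $\iota$ is a homomorphism into the vector group $(U/\Nb)(\R)$. Its
image spans, by Zariski density. Choose a compact generating set of $Q$ that
is invariant under the bounded action of $\Lambda_0$ on $\bar U$. It defines
the same Cayley graph for the semidirect product law as for the direct
product law. With the latter, $Q$ maps properly and cocompactly to
$$
\{(u,t)\in\bar U\times(\Lambda_0\otimes\R):u\equiv\iota(t)\}
\cong\bar U\times\ker(\iota\otimes\R).
$$
So $1+|(\bar x,e)|_Q\asymp1+|\bar x|_{\bar U}$ for $x\in\wh N$.

This and the submultiplicativity of matrix norms give the lower bound for
$|x|$. For the upper bound, lift $(\bar x,e)$ to $y\in\wh N$ with
$|y|\lesssim1+|\bar x|_{\bar U}$. By Step 2, $y^{-1}x$ is within bounded
distance of $E$, and Step 1 bounds its length.
\end{proof}

\subsection*{D. The last layer}
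Put $Z=G\cap\uf_d(\Q)$. Then $\bar G=G/Z$ is graded of step $d-1$. The
subgroup $Z$ is central in $N$, and $G$ acts on it through $\Lambda$. Define
$$
V=\bigl(\Nb(\R)\cap\uf_d(\R)\bigr)+\bigl(\ef\cap\uf_d(\Ad)\bigr).
$$
In each $p$-adic factor of $\uf_d(\Ad)$, project onto $V$ along a
$\Lambda$-invariant complement. By Lemma \ref{lem-length}, this projection
has compact kernel on $\wh N\cap\uf_d(\Ad)$. By \eqref{cocompact}, it embeds
$Z$ equivariantly as a cocompact lattice in $V$. We decompose
$$
V=V^0\oplus\bigoplus_{\alpha\in\Ac}V^\alpha,\qquad
V^0=W\oplus W^\perp,\qquad W=V^0\cap\ef ,
$$
where $\Ac$ is the set of non-zero weights of $V$. The neutral part $V^0$
carries a $G$-invariant norm, and $W^\perp$ is a real, invariant complement
of $W$. On the layer of degree $d$ of $\bar U$ one has
$1+|v|_{\bar U}\asymp1+\|v\|^{1/d}$; see {\sc Guivarc'h}~\cite{Gu}. Thus, for
$z\in Z$ with component $z^\perp$ in $W^\perp$, and for $v\in W^\perp$,
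\begin{equation}\label{sizes}
\|z\|\le e^{C|z|},\qquad\|z^\perp\|\le(C|z|)^d,\qquad
|v|\lesssim1+\|v\|^{1/d}.
\end{equation}

\subsection*{E. Smoothing kernels}
The characters of a space $Y$ are $y\mapsto\mathbf e(\theta\cdot y)$, where
$\mathbf e$ is the standard character of $\Ad$ and $\theta$ runs through the
linear dual $Y^*$. Fix a smooth function $\omega$ that equals $1$ on
$[0,\frac12]$ and $0$ on $[1,\infty)$. For $s>0$, define $\varphi^Y_s$ by its
Fourier transform $\prod_\F\omega(s\|\theta_\F\|)$. It has integral $1$, and
scaling in each factor gives
\begin{equation}\label{kernel}
\|\varphi_s^Y\|_1\lesssim1,\quad
\int_{\|y\|>\rho}|\varphi_s^Y|\lesssim\Bigl(\frac s\rho\Bigr)^8,\quad
\|\delta_y*\varphi_s^Y-\varphi_s^Y\|_1\lesssim\frac{\|y\|}s .
\end{equation}
Let $\nu$ be a finite positive measure, $\psi$ a Schwartz--Bruhat function
and $B\subset Y$ a compact set. Using Fourier inversion on $B+B$ and the
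triangle inequality outside, we get
\begin{equation}\label{L1}
\|\psi*\nu\|_1\le\operatorname{vol}(B+B)\int|\wh\psi\,\wh\nu|
+\|\psi\|_1\,\nu(B^c)+\nu(Y)\int_{B^c}|\psi| .
\end{equation}

\section{The neutral directions}\label{neutral}

In this section we assume that Theorem \ref{th-main} holds for $\bar G$ and
the image $\bar\mu$ of $\mu$. Bars now denote images in $\bar G$. We treat
two cases in parallel:
$$
\begin{array}{llll}
\text{(I)}&Y=W^\perp,&Y'=W^\perp,&s(r)=r^d;\\[2pt]
\text{(II)}&Y=V^0,&Y'=W,&s(r)=e^r.
\end{array}
$$
In both, the component $z^Y$ of $z\in Z$ satisfies $\|z^Y\|\le s(C|z|)$.

\begin{pro}\label{pro-neutral}
For every $D$ there are $D',K$ with the following property. Let $R\ge1$, and
let $h\in Z$ satisfy $|h|\le R$ and $\operatorname{dist}(h^Y,Y')\le D$. For
some $n\le KR^2$, two random elements $X,X'$ with law $\mu^n$ can be coupled
so that, with probability at least $\frac12$, the element
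$\tilde h=(hX)^{-1}X'$ lies in $Z$ and satisfies $|\tilde h|\le KR$ and
$\|\tilde h^Y\|\le D'$.
\end{pro}

If $Y'=0$ one takes $n=0$, so we assume $Y'\ne0$.

\subsection*{A. Induced representations}
For $\theta\in Y^*$, let $\pi_\theta$ be the representation of $G$ by right
translations on the functions $f$ with
$f(zg)=\mathbf e(\theta\cdot z^Y)f(g)$ and $|f|\in\ell^2(\bar G)$. Its
restriction to $N$ is a direct sum over the cosets $gN$. On the summand
belonging to $gN$, the group $Z$ acts by the scalar character $\theta\circ g$.
The following sets of frequencies are $G$-invariant:
$$
\Theta_r=\Bigl\{\theta\in Y^*:\ \|\theta\|\le1,\quad
\frac1{2s(5r/4)}\le\|\theta|_{Y'}\|\le\frac1{s(r)}\Bigr\}.
$$

\begin{lem}\label{lem-comm}
In case {\rm(II)}, for large $r$ there is a probability measure $\zeta_r$ on
$\{x\in N:|x|\le Cr\}$ such that, for all $\theta\in\Theta_r$ and all unit
vectors $f,f'$,
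$$
\sum_x\zeta_r(x)\,\sup_{z\in Z}|\langle\pi_\theta(zx)f,f'\rangle|
\lesssim e^{-r/16}.
$$
\end{lem}

\begin{proof}
By Cauchy--Schwarz it is enough to treat one summand. Thus let $\pi$ be a
unitary representation of $N$ in which $Z$ acts by some $\theta\in\Theta_r$.
The supremum can then be omitted.

By \eqref{edef}, $W$ is spanned by finitely many brackets $[x,y]$. Here $x,y$
are defined over one factor $\F$, have degrees $k$ and $d-k$ for some $k$,
and have opposite non-zero weights. In particular $d\ge2$, and we may regard
$\theta$ as a functional on $\uf_d(\Ad)$ by projecting onto $V^0$. We
construct a measure for each pair $(x,y)$, and let $\zeta_r$ be the
convolution of these measures. After conditioning on the other factors, it
suffices to prove the bound for a pair such that $\tau=\theta\cdot[x,y]$
satisfies $|\tau|\asymp\|\theta|_W\|$.

Choose an integer $J\asymp e^{3r/4}$, a power of $p$ if $\F=\Q_p$. Put
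$I=\{0,\dots,J-1\}$ if $\F=\R$, and $I=J^{-1}\{0,\dots,J-1\}$ otherwise. Then
$J|\tau|\lesssim e^{-r/4}$ and $J^2|\tau|\gtrsim e^{r/4}$. By
\eqref{cocompact} and Lemma \ref{lem-length}, for $i,j\in I$ there are
$a_i,b_j\in N$ of length $O(r)$ with
$$
a_i=ix+\xi_i+(\text{degree}>k),\qquad b_j=jy+\eta_j+(\text{degree}>d-k),
$$
where $\xi_i\in\uf_k(\Ad)$ and $\eta_j\in\uf_{d-k}(\Ad)$ are bounded. Our
measure is the law of $a_ib_j$ for independent, uniform $i,j$.

Write $A_i=\pi(a_i)$ and $B_j=\pi(b_j)$. The commutator of $a_i$ and $b_j$ is
the central element $[ix+\xi_i,jy+\eta_j]$. Its mixed terms lie in $\ef$.
Hence $A_iB_j=H_{ij}B_jA_i$, with
$$
H_{ij}=\mathbf e(\tau ij)\,\mathbf e(\theta\cdot[\xi_i,\eta_j])+O(e^{-r/4}).
$$
The matrix $(\mathbf e(\tau ij))$ has operator norm $O(|\tau|^{-1/2})$. For
$\F=\R$ this is the large sieve inequality. For $\F=\Q_p$ the matrix is a
periodic repetition of a Fourier matrix of order $J^2|\tau|$. Entrywise
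multiplication by $\mathbf e(\theta\cdot[\xi_i,\eta_j])$ increases norms by
at most a constant factor. Indeed, its real factor expands into an absolutely
convergent series of products, and its $p$-adic factors are constant on
boundedly many rectangles. Therefore $\|H\|\lesssim Je^{-r/8}$. Finally,
$$
|\langle A_iB_jf,f'\rangle|^2
=H_{ij}\,\langle A_if\otimes A_i^*f',\,B_j^*f'\otimes B_jf\rangle .
$$
On the right, the first unit vector depends only on $i$ and the second only
on $j$. So the sum over $i,j$ is at most $J\|H\|\lesssim J^2e^{-r/8}$, and
Cauchy--Schwarz concludes the proof.
\end{proof}

\begin{lem}\label{lem-gain}
There are $r_0,C,a>0$ such that for $r\ge r_0$ and $m\ge Cr^2$ there is a
measure $0\le F\le\mu^m$ with $\|\mu^m-F\|_1\le e^{-am/r^2}$ and
$$
\sup_{\theta\in\Theta_r}\|\pi_\theta(F)\|\le
\begin{cases}e^{-am/r^2}&\text{in case {\rm(I)}},\\
e^{-am/r}&\text{in case {\rm(II)}}.\end{cases}
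$$
\end{lem}

\begin{proof}
(I) Let $(v_i)$ be an orthonormal basis of $Y$. By \eqref{cocompact} and
\eqref{sizes}, there are $z_i\in Z$ of length $O(r)$ with
$z_i^Y=v_i/(4\|\theta\|)+O(1)$. For every $g$, one of the numbers
$|(\theta\circ g)\cdot z_i^Y|$ lies between a positive constant and
$\frac13$. Hence
$$
\|f\|^2\lesssim\sum_i\|\pi_\theta(z_i)f-f\|^2
\lesssim r^2\langle f-\pi_\theta(\mu)f,f\rangle .
$$
Since $\mu(e)>0$, this gives $\|\pi_\theta(\mu)\|\le1-a/r^2$. Take $F=\mu^m$.

(II) By the theorem for $\bar G$, there is $m_1\asymp r^2$ such that
$p=\bar\mu^{m_1}$ satisfies $\|\bar\zeta_r*p-p\|_1\le\frac12$. The measure
$$
F_1(g)=\mu^{m_1}(g)\min\{1,(\bar\zeta_r*p)(\bar g)/p(\bar g)\}
$$
has mass at least $\frac34$, and its image is dominated by $\bar\zeta_r*p$.
For unit vectors $f,f'$, Lemma \ref{lem-comm} yields
$$
|\langle\pi_\theta(F_1)f,f'\rangle|\le\sum_{\bar g}p(\bar g)\sum_x\zeta_r(x)
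\sup_{z}|\langle\pi_\theta(zx)\pi_\theta(g)f,f'\rangle|\lesssim e^{-r/16}.
$$
Put $k=\lfloor m/m_1\rfloor$ and expand
$\mu^m=(F_1+(\mu^{m_1}-F_1))^k*\mu^{m-km_1}$. Let $F$ be the sum of the terms
with at least $k/2$ factors $F_1$. The omitted mass is at most $e^{-k/8}$,
and $\|\pi_\theta(F)\|\le2^k(Ce^{-r/16})^{k/2}$.
\end{proof}

\subsection*{B. From $\ell^2$ to $\ell^1$}
For a finitely supported measure $\nu$ on $G$, put
$$
\wh\nu(\theta,g)=\sum_{z\in Z}\nu(zg)\,\mathbf e(-\theta\cdot z^Y).
$$
This function of $g$ belongs to the space of $\pi_\theta$, and replacing
$\nu$ by $\nu*F$ applies $\pi_\theta(F)^*$ to it.

\begin{lem}\label{lem-cake}
Fix $l\ge1$ and let $p=\bar\mu^l$. For a finitely supported $F\ge0$ define
$$
F^\sharp=\sum_{x,g}\mu^l(x)F(g)\min\{1,p(\bar x\bar g)/p(\bar x)\}\,\delta_{xg}.
$$
Then $0\le F^\sharp\le\mu^l*F$, and
$$
\|\mu^l*F-F^\sharp\|_1\le\sum_gF(g)\|p*\delta_{\bar g}-p\|_1,\qquad
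\sum_{\bar g\in\bar G}|\wh{F^\sharp}(\theta,g)|\le\|\pi_\theta(F)\| .
$$
\end{lem}

\begin{proof}
Only the last inequality needs an argument. Let $\Omega_t=\{p>t\}\subset\bar G$,
and lift $p$ and $\mathbf 1_{\Omega_t}$ to $G$. Then
$$
F^\sharp=\int_0^\infty\mathbf 1_{\Omega_t}\cdot
\bigl((\mathbf 1_{\Omega_t}\mu^l/p)*F\bigr)\,dt .
$$
The transform of $\mathbf 1_{\Omega_t}\mu^l/p$ has modulus at most
$\mathbf 1_{\Omega_t}$. By Cauchy--Schwarz, the transform of the integrand
has $\ell^1(\bar G)$-norm at most $\|\pi_\theta(F)\|\,|\Omega_t|$. Now use
$\int_0^\infty|\Omega_t|\,dt=1$.
\end{proof}

\subsection*{C. The coupling}

\begin{proof}[Proof of Proposition \ref{pro-neutral}]
Choose a shortest representative $g$ of each coset of $Z$. For a finitely
supported signed measure $\nu$ on $G$ and $\psi\in L^1(Y)$, put
$$
\|\nu\|_\psi=\sum_{\bar g}\int_Y\Bigl|\sum_{z\in Z}\nu(zg)\,\psi(y-z^Y)\Bigr|\,dy .
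$$
Fix a small $\ep>0$. Let $\chi$ be the probability density proportional to
$(\varphi^Y_b)^2$. For large $b$, its Fourier transform vanishes for
$\|\theta\|>1/(2s(r_0))$, and $\|\delta_y*\chi-\chi\|_1\le\ep$ for
$\|y\|\le D$. We shall show that $\|\delta_h*\mu^n-\mu^n\|_\chi\lesssim\ep$.

\smallskip\noindent\emph{Step 1: decomposition.}
Apply Lemma \ref{lem-cake} with $l=Lm$, and put $n=l+m$ and
$\nu=(\mu^m)^\sharp$. By \eqref{diff} and the theorem for $\bar G$, we can fix
$L$ so that $\|\mu^n-\nu\|_1\le\ep$ for all $m$.

Let $r_j=(5/4)^jr_0$ and $\lambda_j=\sqrt m/r_j$. Given a large $\lambda_*$,
let $J$ be the last index with $\lambda_J\ge\lambda_*$. Regard
$\varphi^{Y'}_{s(r_j)}$ as a measure on $Y$, and set
$$
\chi_j=\chi*\varphi^{Y'}_{s(r_j)},\qquad\psi_j=\chi_j-\chi_{j+1}.
$$
Then $\chi=\chi_0=\chi_J+\sum_{j<J}\psi_j$, and $\wh\psi_j$ is supported in
$\Theta_{r_j}$.

\smallskip\noindent\emph{Step 2: one scale.}
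Let $F_j$ be given by Lemma \ref{lem-gain} for $r=r_j$. Replacing $\nu$ by
$F_j^\sharp$ changes $\|\nu\|_{\psi_j}$ by $O(e^{-a\lambda_j^2})$. We apply
\eqref{L1} to $F_j^\sharp$ on each coset and add the results. For $B$ we take
the ball of radius $\rho_j=s(2C\sqrt{\lambda_jn})$.

If $|zg|\le\sqrt{\lambda_jn}$, then $z^Y\in B$. Since $F_j^\sharp\le\mu^n$,
the last two terms of \eqref{L1} contribute $O(\lambda_j^{-1/2})$ in total,
by \eqref{diff} and \eqref{kernel}. By Lemma \ref{lem-cake}, the first term
contributes at most
$$
C\rho_j^{\dim Y}\,\|\wh\psi_j\|_1\sup_{\Theta_{r_j}}\|\pi_\theta(F_j)\|
\lesssim
\begin{cases}
\lambda_j^{3d\dim Y/2}\,e^{-a\lambda_j^2}&\text{in case (I)},\\[2pt]
\exp\bigl(C\sqrt{\lambda_jm}-a\lambda_j\sqrt m\bigr)&\text{in case (II)}.
\end{cases}
$$
Here we used $\|\wh\psi_j\|_1\lesssim s(r_j)^{-\dim Y}$ in case (I), and
$\|\wh\psi_j\|_1\lesssim1$ in case (II). The constants may depend on $L$ and
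$\chi$, but not on $m$, $j$ or $\lambda_*$. As the $\lambda_j$ form a
geometric progression, we can fix $\lambda_*$ so that
$\sum_{j<J}\|\nu\|_{\psi_j}\le\ep$.

\smallskip\noindent\emph{Step 3: conclusion.}
We have $r_J\ge\frac45\sqrt m/\lambda_*$. If $m/R^2$ is large enough, then
\eqref{kernel} gives
$$
\|\delta_{h^Y}*\chi_J-\chi_J\|_1\lesssim\ep+\frac{s(CR)+D}{s(r_J)}\le2\ep .
$$
Together with Steps 1 and 2, this proves
$\|\delta_h*\mu^n-\mu^n\|_\chi\lesssim\ep$.

Now map a random element $zg$ to $(\bar g,z^Y+\xi)$, where $\xi$ is
independent with density $\chi$. The images of $hX$ and $X'$ can be coupled
to agree with probability $1-O(\ep)$. When they agree, $X'(hX)^{-1}$ lies in
$Z$, and its $Y$-component is the difference of two variables with density
$\chi$. The conjugate element $\tilde h$ has a $Y$-component of the same
norm. Choose $D'$ large, and bound $|\tilde h|$ by \eqref{diff}.
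\end{proof}

\section{The hyperbolic directions}\label{hyp}

\begin{pro}\label{pro-hyp}
For every $D$ there is $K$ such that
$\|\delta_h*\mu^n-\mu^n\|_1\le2-\frac3{16}$ whenever $h\in Z$ has neutral
component $\|h^0\|\le D$, and $n\ge K|h|^2$.
\end{pro}

\subsection*{A. Polyhedra and switches}
As $\Lambda/\Lambda_0$ is finite, the translation action of $\Lambda_0$ on
$\R^k=\Lambda_0\otimes\R$ extends to an action of $\Lambda$, hence of $G$, by
affine isometries for a suitable inner product. Place the origin at a minimum
of $x\mapsto\sum\mu(g)\|gx-x\|^2$, and put $M(g)=g\cdot0$. By symmetry,
$\sum\mu(g)M(g)=0$. So $M_j=M(X_j)$ is a martingale with bounded increments,
driven by an irreducible chain on the finite set $G/\Gamma$. The martingale
invariance principle applies. The limiting Brownian motion is non-degenerate,
because the orbit of $0$ spans $\R^k$.

The weights $\alpha\in\Ac$ are non-zero linear functionals on $\R^k$,
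permuted by the linear parts of the action. Writing $g$ as an element of
$\Gamma$ times one of finitely many representatives, we get
\begin{equation}\label{action}
\|g^{-1}v\|\asymp\max_\alpha e^{-\alpha(M(g))}\|v^\alpha\|,\qquad
\|\theta\circ g\|\asymp\max_\alpha e^{\alpha(M(g))}\|\theta^\alpha\|
\end{equation}
for $v\in V$ and $\theta\in V^*$, with maxima over $\Ac\cup\{0\}$. For
$c\in\R^\Ac$ and a large constant $b$, define
$$
f_c(x)=\max_{\alpha\in\Ac}\bigl(\alpha(x)-c_\alpha\bigr),\qquad
\Phi_c=\varphi_b^{V^0}\otimes\bigotimes_{\alpha\in\Ac}
\varphi^{V^\alpha}_{be^{c_\alpha}} .
$$
Thus each polyhedron $\{f_c\le0\}$ comes with a smoothing kernel on $V$. Put
$c(x)=(\alpha(x))_{\alpha\in\Ac}$.

Let $S$ be the support of $\mu$. Choose $w$ so that a step in $S$ changes
each $\alpha(M)$ by at most $w-1$. The \emph{layer} of $c$ is the set
$\{-w\le f_c\le0\}$. We now fix $b$, and then a finitely supported
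probability measure $\sigma$ on $Z$, so that the following hold.
\begin{itemize}
\item[(S1)] If $\|h^0\|\le D$ and $\|h\|\le e^{-f_c(M(g))}$, then
$\|\delta_{gh}*\Phi_c-\Phi_c\|_1\le\frac14$. Here $gh$ denotes the action of
$g$ on $h\in V$.
\item[(S2)] Let $c'$ arise from $c$ by adding $1$ to $c_\alpha$. If
$f_c(M(g))\le0$ and $\alpha(M(g))\ge c_\alpha-w$, then
$|\wh\sigma(\theta\circ g)|\le\frac12$ for all $\theta$ in the support of
$\wh\Phi_c-\wh\Phi_{c'}$.
\item[(S3)] Let $u$ be the normalized indicator of a fixed, relatively
compact fundamental domain of $Z$ in $V$. For all $g$,
$$\|g_*(\sigma*u)-g_*(\sigma*u)*\Phi_{c(M(g))}\|_1\le\tfrac18 .$$
\end{itemize}
By \eqref{kernel} and \eqref{action}, the norm in (S1) is $O((1+D)/b)$. The
frequencies $\theta\circ g$ in (S2) lie in a compact annulus with radii
$e^{-w}/(Cb)$ and $C/b$. For large $b$, this annulus misses the discrete
annihilator of $Z$. Take $\sigma$ uniform on a sufficiently invariant
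F{\o}lner set of $Z$. Then (S2) follows by compactness from
$|\wh\sigma(\theta)|\,|1-\mathbf e(\theta\cdot z)|\le\|\delta_z*\sigma-\sigma\|_1$.
Moreover, $\sigma*u$ is then nearly invariant under a prescribed compact
subset of $V$. This gives (S3), because the kernels $g^{-1}_*\Phi_{c(M(g))}$
have integral $1$, bounded norm and uniformly small tails.

Replacing $\mu$ by a power, and keeping $S$ and $w$, we can write
$\mu=p_0\sigma+(1-p_0)\mu'$ with $0<p_0<1$ and
$S\subset\operatorname{supp}\mu'$. The steps drawn from $\sigma$ are called
\emph{switches}. They do not change $M$. Condition on the switch times and on
all other steps, and let $g_j$ be the product of the other steps up to time
$j$. Then $X_n=zg_n$, where $z\in Z$ has law
\begin{equation}\label{nu}
\nu=\text{the convolution of the }(g_j)_*\sigma\text{ over the switch times }j\le n .
\end{equation}

With $c,c'$ as in (S2), we call $c\to c'$ a \emph{move of strength $\ell$} if
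$g=g_j$ satisfies the two conditions of (S2) at $\ell$ switch times $j$.

\begin{lem}\label{lem-move}
A move of strength $\ell$ satisfies
$\|\nu*(\Phi_c-\Phi_{c'})\|_1\le C_0\ell^{-8}$.
\end{lem}

\begin{proof}
Convolution with a probability measure is a contraction, so we may keep only
those $\ell$ factors of $\nu$. By \eqref{action}, their convolution is
supported in the box $B$ with radii $C\ell b$ in $V^0$ and
$C\ell be^{c_\alpha}$ in $V^\alpha$. Now \eqref{L1}, (S2) and \eqref{kernel}
give the bound $O(\ell^{\dim V}2^{-\ell}+\ell^{-8})$.
\end{proof}

We call $C_0\ell^{-8}$ the \emph{cost} of the move. Different moves may use
the same switches. Our aim is to find a chain of moves of small total cost,
leading from a single switch to a polyhedron that contains $M_n$ deep in its
interior. Until the final proof of this section, we assume $\Ac\ne\emptyset$.

\subsection*{B. Crossing a layer}

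\begin{lem}\label{lem-cross}
Fix $\eta>0$. The following holds with probability tending to $1$ as
$m\to\infty$. For every $c$ with
$$
f_c(0)\le-\eta\sqrt m\quad\text{and}\quad\max_{j\le m}f_c(M_j)\ge\eta\sqrt m ,
$$
at least $m^{1/4}$ switches are made in the layer of $c$ up to time $m$.
\end{lem}

\begin{proof}
Put $J=4|\Ac|+1$. By Proposition \ref{pro-BM} and the invariance principle,
the following event has probability close to $1$ for small $\eta'$ and large
$m$: for every $c$ as above, $f_c(M_j)$ makes $J$ successive descents from
above $0$ to below $-\eta'\sqrt m-1$ before time $m$.

Round each $c_\alpha$ down to an integer. Truncate it at $Cm$, with $C$ so
large that this does not affect the values of $f_c(M_j)$ above $-m$. This
leaves $O(m^{|\Ac|})$ functions $f$. For each of them, we bound the
probability of $J$ descents from above $0$ to below $-\eta'\sqrt m$ with
fewer than $m^{1/4}$ switches in $\mathcal L=\{1-w\le f\le0\}$. Such switches
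lie in the original layer.

A \emph{trial} starts at a time when $f(M_j)\ge-w$. It fails at the next
switch in $\mathcal L$, and it succeeds if $f(M_j)\le-\eta'\sqrt m$ happens
first. The next trial starts as soon as possible. Let $b_1$ bound the
increments of all $\alpha(M_j)$, and put
$$
\Psi_j=\max\{0,-f(M_j)-w-b_1\}.
$$
If $f(M_j)>-w$, then $\Psi_j=\Psi_{j+1}=0$. If $f(M_j)<-w-2b_1$, then $\Psi$
has non-positive conditional drift, since $f$ is convex and $M$ is a
martingale. In the remaining band, $\Psi$ increases by at most $b_1$.

From any point of this band, a word in $S$ of bounded length raises the
largest $\alpha-c_\alpha$ above $0$. By the choice of $w$, it passes through
$\mathcal L$. So, with probability bounded below, a switch in $\mathcal L$
follows within bounded time. The expected number of visits to the band during
a trial is therefore bounded. By optional stopping, a trial succeeds with
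conditional probability $O(1/(\eta'\sqrt m))$.

Each descent produces a success. The event in question thus requires $J$
successes among the first $m^{1/4}+J$ trials, which has probability
$O(m^{-J/4})$. Since $J/4>|\Ac|$, a union bound completes the proof.
\end{proof}

\subsection*{C. Propagation through the scales}
Fix a small $\kappa>0$. A stretch of the path, together with its switch
times, is \emph{$(a,i)$-regular} if it has length at most $4^i$ and the
following property: whenever $f_c\le-a$ at its initial point and
$f_c>-\kappa2^i$ at its final point, it contains at least $2^{i/2-1}$
switches in the layer of $c$.

On such a stretch, start from any $c$ with $f_c\le-a$ at the initial point.
As long as $f_c>-\kappa2^i$ at the final point, there is a move of strength
at least $2^{i/2-1}/|\Ac|$, by the pigeonhole principle. Moves only decrease
$f_c$. A move that increases $c_\alpha$ requires $c_\alpha$ to be within $w$
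of some $\alpha(M_j)$, so there are $O(4^i)$ moves in all. Their total cost
is $O(4^{-i})$. For large $i$ we conclude that
\begin{equation}\label{greedy}
\text{at cost at most $2^{-i}$ we reach $f_c\le-\kappa2^i$ at the final point.}
\end{equation}

Now let the stretch have length $m\in\{1,2,3\}\cdot4^{i-1}$. By the invariance
principle, we can choose $\kappa$ so that, for large $i$ and with probability
at least $\frac78$,
$$
\max_{j\le m}\alpha(M_j-M_m)\ge2\kappa2^i\quad\text{for all }\alpha\in\Ac .
$$
On this event, $f_c(M_m)>-\kappa2^i$ implies $\max_jf_c(M_j)\ge\kappa2^i$.
By Lemma \ref{lem-cross}, for large $i$,
\begin{equation}\label{regular}
\text{the stretch is $(\kappa2^{i-1},i)$-regular with probability at least }\tfrac34 .
\end{equation}

Fix a large $i_0\ge4$. For $i\ge i_0$, call a stretch of length $4^i$
\emph{alive} if it contains a switch at some position $x$, and its switches
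provide a chain of moves from $c(x)$ to some $c$ with $f_c\le-\kappa2^i$ at
the final point, at total cost at most $2^{-i_0}+\dots+2^{-i}$. Regularity
and being alive are invariant under the action of $G$ on $\R^k$. They
therefore depend only on the steps and switch times within the stretch.

\begin{lem}\label{lem-alive}
For large $i$, a stretch of length $4^i$ is alive with probability at least
$\frac3{16}$.
\end{lem}

\begin{proof}
Call this probability $p_i$. First we check that $p_{i_0}>0$. Take a closed
path with steps in $S$, of length $O(2^{i_0})$, on which every $\alpha$
exceeds $\kappa2^{i_0}$ somewhere. Insert $\lceil2^{i_0/2}\rceil$ switches at
each of its vertices, and further switches at the end to reach length
$4^{i_0}$. This is possible for large $i_0$. Steps in $S$ cannot jump over a
layer, so the result is $(0,i_0)$-regular. By \eqref{greedy} it is alive.

For $i>i_0$, divide the stretch into four equal parts. By \eqref{greedy}, it
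is alive if one of the first three parts is alive and the remainder after
that part is $(\kappa2^{i-1},i)$-regular. By independence and
\eqref{regular}, each of these three events has probability at least
$\frac34p_{i-1}$. Any two of them intersect with probability at most
$p_{i-1}^2$. Thus
$$
p_i\ge\max\{\tfrac34p_{i-1},\ \tfrac94p_{i-1}-3p_{i-1}^2\}.
$$
So $p_i\ge\frac32p_{i-1}$ if $p_{i-1}\le\frac14$, and $p_i\ge\frac3{16}$
otherwise.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro-hyp}]
Let $h\ne e$. By \eqref{sizes}, we can choose $n=4^i\lesssim|h|^2$ such that
Lemma \ref{lem-alive} applies and $\|h\|\le e^{\kappa2^i}$. With $\nu$ as in
\eqref{nu} and $h'=g_nhg_n^{-1}$, symmetry and convexity give
$$
\|\delta_h*\mu^n-\mu^n\|_1=\|\mu^n*\delta_h-\mu^n\|_1
\le\E\|\delta_{h'}*\nu-\nu\|_1 .
$$
Suppose that the path is alive, with a chain from the switch at time $j$ to
$c$. Put $u'=(g_j)_*u$. This is the normalized indicator of a fundamental
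domain of $Z$, so convolution with $u'$ embeds $\ell^1(Z)$ isometrically in
$L^1(V)$. By (S3) and Lemma \ref{lem-move},
$$
\|\nu*u'-\nu*u'*\Phi_c\|_1\le\tfrac18+\tfrac18 .
$$
With (S1), we get $\|\delta_{h'}*\nu-\nu\|_1\le\frac34$. On the remaining
paths the norm is at most $2$, and Lemma \ref{lem-alive} gives the claim.

If $\Ac=\emptyset$, there is only one kernel $\Phi_c$, and (S1) holds
whenever $\|h\|\le D$. The same argument then applies, without moves, to
every path that contains a switch.
\end{proof}

\section{Proof of the main theorem}\label{end}

\begin{proof}[Proof of Theorem \ref{th-main} and Corollary \ref{cor-main}]
By Lemmas \ref{lem-iter} and \ref{lem-cover}, we have to prove \eqref{O} for
graded groups. We use induction on the step $d$. For $d=0$ the group is
virtually abelian, and \eqref{O} follows from \cite[Theorem 5.1]{HS}.

Let $d\ge1$. By induction and Lemma \ref{lem-iter}, Theorem \ref{th-main}
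holds for $\bar G$. Start two walks at $g\ne e$ and at $e$. When they are at
$x$ and $x'$, call $h=x^{-1}x'$ their discrepancy. We couple them in four
stages.
\begin{enumerate}
\item An optimal coupling in $\bar G$, together with \eqref{diff}, achieves
$h\in Z$ and $|h|\lesssim|g|$ with probability at least $\frac12$.
\item Case (I) of Proposition \ref{pro-neutral} makes $\|h^\perp\|$ bounded,
with conditional probability at least $\frac12$.
\item Case (II) then applies and makes $\|h^0\|$ bounded, with conditional
probability at least $\frac12$.
\item Proposition \ref{pro-hyp} achieves $h=e$ with conditional probability
at least $\frac3{32}$.
\end{enumerate}
Successful stages preserve $h\in Z$ and $|h|\lesssim|g|$, and each takes
$O(|g|^2)$ steps. If a stage fails, let the walks continue independently.
They have therefore met by time $K|g|^2$ with probability at least
$\frac3{256}$, which is \eqref{O}.
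\end{proof}

\section{Appendix: Brownian motion and convex polyhedra}

Let $B$ be a non-degenerate Brownian motion in $\R^k$, started at $0$. Let
$\Ac$ be a finite set of non-zero linear functionals, and define $f_c$ as in
Section \ref{hyp}. We show that $B$ cannot leave any of the polyhedra
$\{f_c\le0\}$ without returning many times. The point is that this holds for
all $c$ simultaneously. After a linear change of coordinates $B$ is standard,
and we use three classical results.
\begin{itemize}
\item[(B1)] Almost surely, a linear Brownian motion $\beta$ has no time $t>0$
with $\beta_s\le\beta_t\le\beta_{s'}$ for all $s<t<s'$ near $t$
({\sc Dvoretzky, Erd\H os and Kakutani}~\cite{DEK}).
\item[(B2)] Let $\mathcal C$ be the open cone over a Lipschitz domain in the
sphere with first Dirichlet eigenvalue $p(p+k-2)$, where $p=p(\mathcal C)>0$.
Started at a fixed point of $\mathcal C$, Brownian motion stays in
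$\mathcal C$ up to time $t$ with probability $O(t^{-p/2})$
({\sc Ba\~nuelos and Smits}~\cite{BS}).
\item[(B3)] Two disjoint such cones satisfy
$p(\mathcal C_1)+p(\mathcal C_2)\ge2$ ({\sc Friedland and Hayman}~\cite{FH}).
Equality holds only for half-spaces; see \cite[Chapter 2]{PSU}.
\end{itemize}

\begin{lem}\label{lem-cone}
Almost surely, there are no $t>0$, $0<\delta<t$ and non-empty
$\Ac'\subset\Ac$ such that $\max_{\alpha\in\Ac'}\alpha(B_s-B_t)$ is $\le0$
for $s\in[t-\delta,t]$ and $\ge0$ for $s\in[t,t+\delta]$.
\end{lem}

\begin{proof}
Fix $\Ac'$, a rational $\delta$ and a bounded range of $t$. Put
$\mathcal C=\{\max_{\Ac'}\alpha\le0\}$. If $\mathcal C$ lies in a hyperplane,
the first condition is impossible. If $\mathcal C$ is a half-space, (B1)
applies. Otherwise, let $p_1,p_2$ be the exponents of the interior and the
exterior of $\mathcal C$. By (B3), $p_1+p_2>2$.

Divide time into intervals of length $\ep$. With probability tending to $1$,
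the oscillation of $B$ on each of them is at most
$\rho=\sqrt\ep\log(1/\ep)$. Suppose that one of them contains such a time
$t$. Then, for time $\delta/2$, the backward increments from its left end
stay within $\rho$ of $\mathcal C$, and the forward increments from its right
end stay within $\rho$ of the exterior. These neighbourhoods lie in
translates of the two cones by vectors of fixed direction and length
$C\rho$. By independence, scaling and (B2), the event has probability
$O(\rho^{p_1+p_2})=o(\ep)$. Sum over the $O(1/\ep)$ intervals and let
$\ep\to0$.
\end{proof}

Fix $\eta>0$ and an integer $J$. Let $\mathcal E(\eta')$ be the set of
continuous paths $\gamma:[0,1]\to\R^k$, $\gamma(0)=0$, with the following
property. For every $c$ with $f_c(0)\le-\eta$ and $\max f_c\circ\gamma\ge\eta$,
the function $f_c\circ\gamma$ makes $J$ successive descents from above
$\eta'$ to below $-\eta'$.

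\begin{pro}\label{pro-BM}
The probability that $B$ lies in the interior of $\mathcal E(\eta')$, for the
uniform topology, tends to $1$ as $\eta'\to0$.
\end{pro}

\begin{proof}
Work on the event of Lemma \ref{lem-cone}. Let $f=f_c$, where some but not
all $c_\alpha$ may be $+\infty$. Suppose that $s<s'$ and
$f(B_s)<0<f(B_{s'})$. We claim that there are $s<v<v'<s'$ with
$f(B_v)>0>f(B_{v'})$. If not, put $t=\inf\{v>s:f(B_v)>0\}$. Then $f\circ B$
is $\le0$ on $[s,t]$ and $\ge0$ on $[t,s']$. This contradicts the lemma for
$\Ac'=\{\alpha:\alpha(B_t)=c_\alpha\}$. Repeating the claim on $[v',s']$, we
find $J$ successive descents from positive to negative values.

Now suppose that $B$ lies in the interior of no $\mathcal E(1/i)$. Then there
are paths $\gamma_i\to B$ and vectors $c^{(i)}$ that witness
$\gamma_i\notin\mathcal E(1/i)$. Along a subsequence,
$c^{(i)}\to c\in[\eta,\infty]^\Ac$. Some $c_\alpha$ is finite, because
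$\max f_{c^{(i)}}\circ\gamma_i\ge\eta$. Hence
$f_{c^{(i)}}\circ\gamma_i\to f_c\circ B$ uniformly. The limit starts negative
and becomes positive, so it has $J$ strict descents. These persist for large
$i$ with amplitudes bounded below, a contradiction. The sets
$\mathcal E(\eta')$ increase as $\eta'$ decreases, and the assertion follows.
\end{proof}

\end{document}
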